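# A Weyl law and a classification of high-energy NLS bound states on compact metric graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The nonlinear Schrödinger equation on a compact metric graph is known to have infinitely many bound states of each mass. We count and classify them. On every graph, and for every odd nonlinearity, there is a distinct pair $\pm u_n$ for each large eigenvalue of the Laplacian, counted with multiplicity. For pure powers $2<p\le6$, on loop-free graphs with at least three vertices and for almost all edge lengths, there are no other bound states of high energy. This gives a nonlinear Weyl law with bounded remainder. The proof rests on two new results about the Laplacian on these graphs. Multiple eigenvalues occur in codimension at least three, as conjectured by Colin de Verdière, and the eigenvalue gaps tend to infinity for almost all edge lengths.

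## 1. Introduction

Let $\mathcal G$ be a connected compact metric graph with edge set $\mathcal E$, $N$ edges, $V$ vertices, edge lengths $\ell=(\ell_e)$ and total length $L$. Functions on $\mathcal G$ are real-valued. Let $H=-d^2/dx^2$, with continuity and Kirchhoff conditions at the vertices. Let $\lambda_1\le\lambda_2\le\dots$ be its eigenvalues and $\varphi_n$ orthonormal eigenfunctions. Dirichlet–Neumann bracketing gives
$$\#\{n:\lambda_n\le k^2\}=Lk/\pi+O(1).\tag{1}$$

A *bound state of mass* $\mu>0$ is a function $u\in D(H)$ such that
$$Hu=\omega u+f(x,u),\qquad \|u\|_2^2=\mu$$
for some $\omega=\omega(u)\in\mathbb R$. Its energy is
$$E(u)=\tfrac12\int_{\mathcal G}u'^2-\int_{\mathcal G}F(x,u),\qquad F(x,s)=\int_0^sf(x,t)\,dt .$$
The main example is the pure power $f=|u|^{p-2}u$, $p>2$.

### Previous results

For pure powers, Dovetta [10] found a sequence of bound states with $E\to\infty$. His result holds for every mass if $p<6$. If $p=6$, it holds for $\mu<\sqrt3\pi/4$ on graphs with a terminal edge and for $\mu<\sqrt3\pi/2$ otherwise. For $p>6$ and small mass, Chang, Jeanjean and Soave [7] found a nonconstant bound state, and Jeanjean and Song [14] found any prescribed finite number of sign-changing ones. Dovetta and Guo [11] study uniqueness of least energy and least energy nodal states.

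The best multiplicity result is due to Galant and Weth [13, Theorem 1.1]. They obtain infinitely many bound states with $\omega\to\infty$, for every mass and all self-adjoint vertex conditions. They assume that $f=f(s)$ is continuous, that $f(s)/|s|$ increases strictly from $-\infty$ to $+\infty$ and tends to $0$ at $0$, and that $F(s/\kappa_0)\le F(-s)\le F(\kappa_0s)$ for some $\kappa_0>1$ and all large $s$. This covers all $p>2$.

These theorems neither count the bound states of high energy nor describe all of them.

### New results

**Theorem 1 (every graph).** *Let $f$ be a Carathéodory function that is bounded on $\mathcal G\times[-R,R]$ for each $R$, and let $\mu>0$. There is a constant $C$ such that the following hold.*

*(a) For all $n$ in an infinite set of integers with bounded gaps, there are distinct bound states $u_n$ of mass $\mu$ with*
$$|\omega(u_n)-\lambda_n|\le C,\qquad |E(u_n)-\tfrac\mu2\lambda_n|\le C,\qquad\|u_n\|_\infty\le C.\tag{2}$$

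*(b) If $f$ is odd in $s$, such $u_n$ exist for all large $n$, and the pairs $\pm u_n$ are distinct. In particular, at least $\frac L\pi\sqrt{2T/\mu}-O(1)$ pairs have energy at most $T$.*

*The same holds for any real self-adjoint vertex conditions, with the quadratic form of $H$ in place of $\int u'^2$.*

Part (a) removes all the structural assumptions on $f$ in the existence theorem of [13]. Our main theorem shows that the count in (b) is generically exact.

Vertices of degree two can be erased without changing the problem. Call a connected combinatorial graph *admissible* if it has no vertex of degree two, no loop, and $V\ge3$. Multiple edges and terminal edges are allowed.

**Theorem 2 (classification and Weyl law).** *For each admissible graph there are $\varepsilon>0$ and a set $\mathcal L\subset(0,\infty)^N$ of full Lebesgue measure with the following property. Let $\ell\in\mathcal L$, $p>2$, $\mu>0$ and $f=|u|^{p-2}u$.*

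*(a) There are $\omega_0,n_0$ such that the bound states of mass $\mu$ with $\omega>\omega_0$ are exactly the functions $\pm u_n$, $n\ge n_0$, where*
$$\begin{aligned}\|u_n-\sqrt\mu\,\varphi_n\|_2&=O(n^{-\varepsilon}),\\ \omega(u_n)&=\lambda_n-\mu^{p/2-1}\|\varphi_n\|_p^p+O(n^{-\varepsilon}),\\ E(u_n)&=\tfrac\mu2\lambda_n-\tfrac1p\mu^{p/2}\|\varphi_n\|_p^p+O(n^{-\varepsilon}).\end{aligned}\tag{3}$$

*(b) If $p\le6$, one can choose $n_0$ and $T_0$ so that these are exactly the bound states of mass $\mu$ with $E>T_0$. Consequently*
$$\#\{\text{pairs }\pm u\text{ of bound states of mass }\mu:\ T_0<E(u)\le T\}=\frac L\pi\sqrt{\frac{2T}\mu}+O(1).$$

Part (b) covers the whole range of exponents in [10], with no restriction on the mass. It is false for the equilateral three-star (Section 6), so some lengths must be excluded.

The main difficulty is linear. The multiplicity of $k^2>0$ as an eigenvalue of $H$ depends only on the point $k\ell$ of $\mathbb T^N=(\mathbb R/2\pi\mathbb Z)^N$. The points of positive multiplicity form the *secular manifold* of Barra and Gaspard [3]. Its singular set $Z$ consists of the points of multiplicity at least two.

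**Theorem 3.** *For every admissible graph:*

*(a) $\dim Z\le N-3$.*

*(b) There is $\varepsilon>0$ such that, for almost every $\ell$, one has $\lambda_{n+1}-\lambda_n\ge n^\varepsilon$ for all large $n$.*

Friedlander's theorem on generic simplicity [12] corresponds to $\dim Z\le N-2$. Colin de Verdière [9] proposed the bound $N-3$ whenever the secular manifold is irreducible; see also [1, §7.3]. Graphs with a loop or with two vertices have a reflection symmetry that makes it reducible, so (a) settles this conjecture. Chamberlain [6] had proved it for trees.

Several ingredients come from earlier work. Comparing minimax levels with linear eigenvalues is classical; see [8]. Large spectral gaps and ODE comparisons of the $L^\infty$ and $L^2$ norms are also used in [13]. The first variation with respect to edge lengths is used as in [9, 12].

## 2. Proof of Theorem 1

Suppose that $-u''-k^2u=h$ on each edge, with $k\ge1$ and $|h|\le b$. By variation of constants, on each edge $u=a\cos(kx+x_0)+r$ with $|r|\le Lb/k$. The $L^2(0,\ell_e)$ norm of $\cos(kx+x_0)$ is bounded below, uniformly in $k\ge1$ and $x_0$. Hence
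$$\|u\|_\infty\le\kappa\,(\|u\|_2+b/k),\qquad\kappa=\kappa(\mathcal G).\tag{4}$$

Put $R=\kappa\sqrt\mu+1$ and $\tilde f(x,s)=f(x,\max(-R,\min(s,R)))$. Then $|\tilde f|\le b$ for some $b$. Let $\tilde F$ and $\tilde E$ be the corresponding primitive and energy. On $\mathcal M=\{u\in H^1(\mathcal G):\|u\|_2^2=\mu\}$ we have
$$\Big|\int\tilde F(x,u)\Big|\le M,\qquad\Big|\int\tilde f(x,u)u\Big|\le M,\qquad M=b\sqrt{L\mu}.$$

The functional $\tilde E|_{\mathcal M}$ is $C^1$ and bounded below. It satisfies the Palais–Smale condition. Indeed, a Palais–Smale sequence $v_j$ is bounded in $H^1$, its multipliers $\omega_j$ are bounded, and
$$v_j=(H+1)^{-1}\big((\omega_j+1)v_j+\tilde f(x,v_j)\big)+o(1)\quad\text{in }H^1,$$
where $(H+1)^{-1}:L^2\to H^1$ is compact.

Suppose that $u$ is a critical point at a level $c_n$ with
$$|c_n-\tfrac\mu2\lambda_n|\le M.\tag{5}$$
Testing its equation with $u$ gives $|\omega-\lambda_n|\le5M/\mu$. For large $n$, (4) then gives $\|u\|_\infty\le R$. So $u$ solves the original equation and satisfies (2). It remains to find critical levels satisfying (5). We use the standard minimax theorems [2, 15]. Let $X_n=\operatorname{span}(\varphi_1,\dots,\varphi_n)$.

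**(a)** Suppose that $\lambda_n-\lambda_{n-1}>4M/\mu$. The set $D=\{u\in\mathcal M\cap X_n:\langle u,\varphi_n\rangle\ge0\}$ is a disc with boundary $\mathcal M\cap X_{n-1}$. Put
$$c_n=\inf\Big\{\max_D\tilde E\circ h:\ h\in C(D,\mathcal M),\ h|_{\partial D}=\mathrm{id}\Big\}.$$
Every $h(D)$ meets $X_{n-1}^\perp$. Otherwise, projecting to $X_{n-1}$ and normalizing would retract $D$ onto $\partial D$. Together with the choice $h=\mathrm{id}$, this proves (5). Moreover
$$c_n>\tfrac\mu2\lambda_{n-1}+M\ge\max_{\partial D}\tilde E,$$
so $c_n$ is critical. Different such indices $n$ give different levels.

By (1) there is $q$ such that $\sqrt{\lambda_{n+q}}-\sqrt{\lambda_n}\ge1$ for large $n$. Thus $\lambda_{n+q}-\lambda_n\to\infty$, and any $q$ consecutive large indices include one satisfying the gap condition.

**(b)** Let $c_n$ be the infimum of $\max_A\tilde E$ over compact symmetric sets $A\subset\mathcal M$ of genus at least $n$. Every such set meets $X_{n-1}^\perp$, and $\mathcal M\cap X_n$ is one of them. So (5) holds. By Lusternik–Schnirelmann theory, each $c_n$ is critical, and a level $c_n=c_{n+1}$ contains infinitely many critical points. We can therefore choose distinct pairs $\pm u_n$. The count follows from (1) and (2).

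For other vertex conditions, replace $H^1(\mathcal G)$ by the form domain and $H+1$ by a positive translate of $H$. Estimate (4) does not involve the vertex conditions. Estimate (1) persists because the resolvent changes by an operator of finite rank. ∎

## 3. Theorem 2 follows from Theorem 3

In this section $f(u)=|u|^{p-2}u$, and all bound states have mass $\mu$. On each edge the quantity
$$h_e=u'^2+\omega u^2+\tfrac2p|u|^p$$
is constant. We extend $u|_e$ to a solution of the ODE on $\mathbb R$. If $u^2$ has period $\tau\le\ell_e$, complete periods cover at least half of $e$, so
$$\mu\ge\frac{\ell_e}{2}\cdot\frac1\tau\int_0^\tau u^2.\tag{6}$$

**Lemma 4.** *If $\omega(u)\ge\omega_1:=\pi^2/\ell_{\min}^2$, then $\|u\|_\infty^2\le6\mu/\ell_{\min}$.*

*Proof.* On an edge where $u\not\equiv0$, the extended solution oscillates periodically between values $\pm a$. By Sturm comparison, consecutive zeros are at distance $\tau\le\pi/\sqrt\omega\le\ell_e$. Between them $|u|$ is concave with maximum $a$, so the mean of $u^2$ is at least $a^2/3$. Apply (6). ∎

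**Lemma 5.** *Let $p\le6$ and $\omega_0>0$. The energies of the bound states with $\omega\le\omega_0$ are bounded above.*

*Proof.* Since $\|u'\|_2^2=\omega\mu+\|u\|_p^p$ and $p\le6$,
$$\sum_e\ell_eh_e=2\|u'\|_2^2-\big(1-\tfrac2p\big)\|u\|_p^p\ge4E(u).$$
It suffices to bound each $h_e$ from above, so assume $h_e\ge1$. The extended solution then oscillates between $\pm a$, where $h_e=\omega a^2+\frac2pa^p\le\omega_0a^2+a^p$. It remains to bound $a$.

Suppose that $a$ is large. Then $\nu=h_ea^{-p}$ lies in $[a^{-p},2]$, and
$$u'^2=a^pq(|u|/a),\qquad q(s)=\nu(1-s^2)+\tfrac2p(s^2-s^p).$$
We have $q\le3$ on $[0,1]$. With $c=c(p)>0$, we also have $q\ge c(a^{-p}+s^2)$ on $[0,\frac12]$ and $q\ge c(1-s)$ on $[\frac12,1]$. Hence $\int_0^1q^{-1/2}\le C\log a$.

The period of $u^2$ is $2a^{1-p/2}\int_0^1q^{-1/2}$, which is at most $\ell_e$ for large $a$. The mean of $u^2$ is
$$a^2\int_0^1s^2q^{-1/2}\Big/\int_0^1q^{-1/2}\ \ge\ c'a^2/\log a .$$
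Now (6) bounds $a$. ∎

Put $\gamma_n=\min(\lambda_n-\lambda_{n-1},\lambda_{n+1}-\lambda_n)$.

**Proposition 6.** *On any compact graph there are constants $d,\gamma_*$, depending on $\mathcal G,p,\mu$, such that:*

*(i) every bound state with $\omega\ge\omega_1$ satisfies $|\omega-\lambda_n|\le d$ for some $n$;*

*(ii) if $n$ is large and $\gamma_n\ge\gamma_*$, exactly two bound states $\pm u_n$ satisfy $|\omega-\lambda_n|\le d$, and (3) holds with errors $O(1/\gamma_n)$.*

*Proof.* By Lemma 4 there is $B$ such that bound states $u,\tilde u$ with frequencies at least $\omega_1$ satisfy
$$\|f(u)\|_2\le B,\qquad\|f(u)-f(\tilde u)\|_2\le B\|u-\tilde u\|_2 .$$
Since $\|(H-\omega)u\|_2\le B$, (i) holds for any $d\ge B/\sqrt\mu$. We also take $d$ larger than the constant in (2). Theorem 1(b) then gives existence in (ii).

Let $|\omega-\lambda_n|\le d$ and $\gamma_n\ge2d$. Write $u=a\varphi_n+w$ with $w\perp\varphi_n$, and let $\Pi$ be the projection onto $\varphi_n^\perp$. Then
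$$(H-\omega)w=\Pi f(u),\qquad(\lambda_n-\omega)a=\langle f(u),\varphi_n\rangle.\tag{7}$$
On $\varphi_n^\perp$, the inverse of $H-\omega$ has norm at most $2/\gamma_n$. Thus $\|w\|_2\le2B/\gamma_n$, which is at most $\sqrt\mu/2$ if $\gamma_*$ is large. After a change of sign, $a=(\mu-\|w\|_2^2)^{1/2}\ge\sqrt\mu/2$.

Let $\tilde u=\tilde a\varphi_n+\tilde w$ be another such state, with $\tilde a>0$ and frequency $\tilde\omega$. Then $|a-\tilde a|\le\|w-\tilde w\|_2$, and (7) gives $|\omega-\tilde\omega|\le C\|w-\tilde w\|_2$. From
$$(H-\omega)(w-\tilde w)=\Pi\big(f(u)-f(\tilde u)\big)+(\omega-\tilde\omega)\tilde w$$
we get $\|w-\tilde w\|_2\le C\gamma_n^{-1}\|w-\tilde w\|_2$. So $u=\tilde u$ if $\gamma_*$ is large.

The bound on $w$ gives the first line of (3). The $\varphi_n$ are uniformly bounded by (4), so the second line follows from (7). The third follows from $E(u)=\frac12\omega\mu+(\frac12-\frac1p)\|u\|_p^p$. ∎

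*Proof of Theorem 2.* Let $\mathcal L$ be the set of lengths given by Theorem 3(b). Then $\gamma_n\ge(n-1)^\varepsilon$ for large $n$. Proposition 6 gives (a), with $n_0$ large and $\omega_0=\lambda_{n_0-1}+d$.

If $p\le6$, the energies of all other bound states are bounded above by Lemma 5. By (3), $E(u_n)$ is eventually strictly increasing and tends to infinity. Enlarge $n_0$ and take $T_0=E(u_{n_0-1})$. This gives (b), and the count follows from (1) and (3). ∎

## 4. Multiple eigenvalues: proof of Theorem 3(a)

### Semialgebraic tools

We regard $\mathbb T^N$ as a real algebraic subset of $\mathbb C^N$, with coordinates $e^{i\theta_e}$. We use the following standard facts about semialgebraic sets and maps; see [5, 16], and [17] for (S5).

- **(S1)** Maps do not increase dimension. A set mapping into a $d$-dimensional set with fibres of dimension at most $d'$ has dimension at most $d+d'$. A $d$-dimensional set contains a smooth $d$-dimensional submanifold.
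- **(S2)** A family of nonempty sets has a semialgebraic selection.
- **(S3)** In a family of real functions of one variable, each function is $C^1$ and monotone on the intervals left after deleting a uniformly bounded number of points.
- **(S4)** (Łojasiewicz.) If $g\ge0$ is continuous on a compact set and has a zero, then $\operatorname{dist}(\cdot,g^{-1}(0))\le Cg^{\delta_0}$ for some $\delta_0\in(0,1]$.
- **(S5)** In a torus, the $r$-neighbourhood of a set of codimension at least $j$ has volume $O(r^j)$.

### The secular matrix

A *half-edge* $b$ is an edge $e(b)$ with a chosen end, located at the vertex $v(b)$. The opposite half-edge is $\bar b$. For $\theta\in\mathbb T^N$, let $K(\theta)$ be the space of real solutions of $-\varphi''=\varphi$, with continuity and Kirchhoff conditions, on the graph with lengths congruent to $\theta$ modulo $2\pi$.

We identify $\varphi$ with the vector $z\in\mathbb C^{2N}$ given by $z_b=\varphi(v(b))-i\varphi'_b$, where $\varphi'_b$ is the outgoing derivative. At distance $s$ along $b$ we have $\varphi=\operatorname{Re}(z_be^{is})$.

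Let $S$ be twice the projection that averages over the half-edges at each vertex, minus the identity. Let $J$ exchange $b$ and $\bar b$, and let $\Theta=\operatorname{diag}(\theta_{e(b)})$. The vertex conditions read $z=S\bar z$, and the equations on the edges read $\bar z=Je^{i\Theta}z$. Put
$$U(\theta)=SJe^{i\Theta},\qquad\iota z=S\bar z .$$
Then $K(\theta)=\{z:U(\theta)z=z=\iota z\}$.

The matrix $U$ is unitary, and $\iota$ is an antiunitary involution with $\iota U\iota=U^{-1}$. So each eigenspace of $U$ has an orthonormal basis of $\iota$-fixed vectors. In particular $\dim_{\mathbb R}K(\theta)=\dim_{\mathbb C}\ker(U(\theta)-I)$. By scaling, the multiplicity of $k^2>0$ is $\dim K(k\ell)$, and $Z=\{\theta:\dim K(\theta)\ge2\}$.

Let $\Pi_e$ be the projection onto the two coordinates of $e$, and let $\mathbf 1=(1,\dots,1)$. Then
$$\partial_{\theta_e}U=iU\Pi_e,\qquad U(\theta+t\mathbf 1)=e^{it}U(\theta).\tag{8}$$
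If $\varphi,\psi\in K(\theta)$ correspond to $z,\zeta$, the function $\varphi\psi+\varphi'\psi'$ is constant on $e$. Its value is
$$a_e(\varphi,\psi):=\tfrac12\langle\Pi_ez,\zeta\rangle .$$
Inner products are linear in the first argument.

By the second identity in (8), for any graph the set $\{\theta:K(\theta)\ne0\}$ has empty interior, and hence positive codimension.

We also use a theorem of Berkolaiko and Liu [4, §3]. *On a connected graph other than a circle, for a dense set of lengths, the spectrum is simple and every eigenfunction either is nonzero at all vertices or is supported on a loop.*

From now until Section 6 the graph is admissible.

**Lemma 7.** *Let $\emptyset\ne\mathcal F\subsetneq\mathcal E$. The set of $(\theta_e)_{e\in\mathcal F}$ for which some nonzero $\varphi\in K(\theta)$ vanishes outside $\mathcal F$ has codimension at least $2$ in $\mathbb T^{\mathcal F}$.*

*Proof.* The condition does not depend on the other coordinates. If the claim fails, the condition therefore holds on a piece of smooth hypersurface in $\mathbb T^N$. The lifts of one of its points to $(0,\infty)^N$ span $\mathbb R^N$. So for some lift $x$, the vector $x$ is transversal to the hypersurface. For every $\ell$ near $x$, the ray $\{k\ell:k>0\}$ meets the lifted hypersurface. Thus an open set of lengths admits an eigenfunction vanishing on an edge. This contradicts [4]. ∎

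### Reduction to orthogonal pairs

Let $W$ be the set of $\theta$ for which there are nonzero $\varphi,\psi\in K(\theta)$ with
$$\varphi\psi+\varphi'\psi'=0\quad\text{on every edge}.\tag{9}$$

**Proposition 8.** $\dim W\le N-3$.

This implies Theorem 3(a). Indeed, suppose that $\dim Z\ge N-2$. Then $Z$ contains a smooth manifold $Y$ of dimension at least $N-2$ on which $\dim K$ is constant. The spaces $\ker(U-I)$ form a smooth bundle over $Y$. Differentiate $Uz=z$ along a tangent vector $\tau$ of $Y$, and pair with $\zeta\in\ker(U-I)$. By (8),
$$\sum_e\tau_ea_e=0\quad\text{as a bilinear form on }K(\theta).$$
So the symmetric forms $a_e$ span a space of dimension at most $2$. This space contains the positive definite form $\sum_ea_e$, so the $a_e$ can be diagonalized simultaneously. Two vectors of a diagonalizing basis satisfy (9). Hence $Y\subset W$, contradicting Proposition 8.

### Proof of Proposition 8

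Split the semialgebraic set of triples $(\theta,\varphi,\psi)$ into finitely many pieces. On each piece we fix the edges and vertices where $\varphi$ vanishes, those where $\psi$ vanishes, and the coincidences among the points
$$P_v=(\varphi(v)^2,\psi(v)^2).$$
We bound the dimension of the set of $\theta$ arising from one piece. Let $\mathcal C$ be the set of edges on which neither function vanishes identically.

If $\mathcal C=\emptyset$, the two functions are supported on disjoint sets of edges. Applying Lemma 7 to both gives codimension at least $4$. So assume $\mathcal C\neq\emptyset$.

**Step 1: local structure.** By (9), on an edge of $\mathcal C$ we can translate the coordinate so that
$$(\varphi,\psi)=(A\cos s,B\sin s),\qquad AB\ne0.\tag{10}$$
The Wronskian $\varphi\psi'-\varphi'\psi$ is constant on each edge and is nonzero exactly on $\mathcal C$. Its outgoing values sum to zero at each vertex. Therefore
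$$\text{no set of vertices has exactly one edge of }\mathcal C\text{ leaving it.}\tag{11}$$
In particular, each vertex $v$ of $\mathcal C$ meets $d_v\ge2$ edges of $\mathcal C$.

By (10), $\varphi$ and $\psi$ do not both vanish at a vertex of $\mathcal C$. Call such a vertex *regular* if $\varphi(v)\psi(v)\ne0$, and *axial* otherwise.

All edges at a regular vertex $v$ lie in $\mathcal C$. For the half-edges $b$ at $v$, put $j_b=\psi(v)\varphi_b'$. By (9), $j_b\ne0$ and $\psi'_b=-\varphi(v)\psi(v)^2/j_b$. The Kirchhoff conditions become
$$\sum_{b\text{ at }v}j_b=0,\qquad\sum_{b\text{ at }v}\frac1{j_b}=0.\tag{12}$$
This is impossible in degree one. In degree three it would imply $\sum j_b^2=0$. So regular vertices have degree at least four.

Call an edge $vw$ of $\mathcal C$ *internal* if $v,w$ are regular and $P_v=P_w$. Call the other edges of $\mathcal C$ *external*. We record what determines $\theta_e$ in each case.

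- *External edge with two axial ends.* By (10), $\theta_e\in\frac\pi2\mathbb Z$.
- *Any other external edge.* The distinct points $P_v,P_w$ lie on the line $x/A^2+y/B^2=1$, so they determine $A^2$ and $B^2$. Up to finitely many choices, they determine the phases $s$ modulo $2\pi$ at both ends, and hence $\theta_e$ and the values $j_b$.
- *Internal edge.* The function $\psi\varphi'=-AB\sin^2s$ has the same value at both ends, so $j_{\bar b}=-j_b$. Also $j_b^2=\psi(v)^2(A^2-\varphi(v)^2)$. So $P_v$ and $j_b$ determine $A^2$, and hence $\theta_e$ up to finitely many choices.

In Steps 2 and 3 we prove the following.

**Claim.** *The set of possible $(\theta_e)_{e\in\mathcal C}$ has codimension at least $2$ in $\mathbb T^{\mathcal C}$. If $\mathcal C=\mathcal E$, it has codimension at least $3$.*

If there is no regular vertex, this set is finite. The Claim then follows from $|\mathcal C|\ge2$ and $N\ge3$. Otherwise, we rescale $\varphi$ and $\psi$ so that $P_v=(1,1)$ at one fixed regular vertex.

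**Step 2: counting parameters.** A *class* is a connected component of the graph formed by the regular vertices and the internal edges. Suppose that a class $Q$ has $n_Q$ vertices, $m_Q$ internal edges and $h_Q$ edges leaving it. The external edges meeting $Q$ are exactly those leaving it. By Step 1,
$$2m_Q+h_Q\ge4n_Q,\qquad h_Q\ne1.\tag{13}$$

The points $P_v$, for $v$ a vertex of $\mathcal C$, depend on two parameters for each class and one for each axial vertex. The normalization removes two parameters.

Fix these points, and fix one of the finitely many choices of the external $j_b$. Since $j_{\bar b}=-j_b$, the internal $j_b$ define a flow on each class $Q$. The first equations in (12) prescribe its divergence. So it lies in an affine space $\mathcal A_Q$ parallel to the cycle space of $Q$, which has dimension $m_Q-n_Q+1$. The flow thus depends on at most $m_Q-r_Q$ parameters, where $r_Q=n_Q-1$.

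We can improve this to $r_Q=n_Q$ under the following condition:

$(*)$ $Q$ contains two parallel edges $e,e'$ and a cycle through $e$ that avoids $e'$.

To see this, let $j,j'$ be the values of the flow on $e,e'$ at a common endpoint $v$. Adding a circulation along the cycle changes $j+j'$. Unless there is no admissible flow at all, $\mathcal A_Q$ therefore contains a nowhere zero flow with $j+j'\neq0$. Replacing $(j,j')$ by $(j+t,j'-t)$ keeps us in $\mathcal A_Q$, and
$$\frac1{j+t}+\frac1{j'-t}=\frac{j+j'}{(j+t)(j'-t)}$$
is not constant in $t$. So the second equation in (12) at $v$ confines the flow to a proper algebraic subset of $\mathcal A_Q$.

We have $|\mathcal C|=\sum_Q(m_Q+h_Q/2)+\sum_{v\text{ axial}}d_v/2$. By (S1) and Step 1, the codimension in the Claim is at least
$$2+\sum_Q\Big(r_Q+\frac{h_Q}2-2\Big)+\sum_{v\text{ axial}}\Big(\frac{d_v}2-1\Big).\tag{14}$$

**Step 3: proof of the Claim.** Suppose first that some class has $h_Q=0$. By connectedness it is the whole graph, and (14) equals $r_Q$. If $V\ge4$, then $r_Q\ge3$. If $V=3$, there are at least six edges, so two of them are parallel. Every cut consists of the edges at one vertex, and so has at least four edges. Deleting the two parallel edges therefore leaves a connected graph. Hence $(*)$ holds and $r_Q=3$.

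Now suppose that $h_Q\ge2$ for all $Q$. We examine the summands in (14), using (13).

- If $n_Q\ge3$, the summand is positive.
- If $n_Q=2$ and $h_Q\ge3$, it is positive.
- If $n_Q=2$ and $h_Q=2$, then $m_Q\ge3$. So $(*)$ holds and the summand is positive.
- If $n_Q=1$, then $h_Q$ is the degree of the vertex. The summand is nonnegative and vanishes only in degree four.
- The summand of an axial vertex is nonnegative. It is positive if $\mathcal C=\mathcal E$, because then $d_v\ne2$.

The codimension is an integer, so this proves the Claim except in one case. In that case $\mathcal C=\mathcal E$, all vertices are regular of degree four, and all edges are external. Then $N=2V$, and the $2V-2$ parameters in $(P_v)$ determine $\theta$ up to finitely many choices.

By (12), the quartic $\prod_{b\text{ at }v}(t-j_b)$ is even. So the half-edges at $v$ split into two pairs with opposite $j_b$, and hence with opposite $(\varphi_b',\psi_b')$. Paired edges have the same $A^2$ and $B^2$. We subdivide the piece so that the pairings are fixed. There are two possibilities.

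- Some pair leads from $v$ to distinct vertices $w,w'$. Then $P_v,P_w,P_{w'}$ are collinear. This is a nontrivial algebraic condition on the normalized parameters, so the dimension is at most $2V-3=N-3$.
- Every pair consists of parallel edges $e,e'$. They run along the ellipse (10) in opposite directions, with the same initial point and the same final point. So $\theta_e+\theta_{e'}=0$ modulo $2\pi$. Each of these relations involves two coordinates, and together they involve all $N\ge6$ coordinates. At least three of them are therefore independent.

This proves the Claim, and with it the proposition when $\mathcal C=\mathcal E$.

**Step 4: the case $\mathcal C\ne\mathcal E$.** Some edge outside $\mathcal C$ meets a vertex of $\mathcal C$. One of the two functions, say $\varphi$, is nonzero at that vertex. So the set $\mathcal F$ of edges outside $\mathcal C$ on which $\varphi\not\equiv0$ is nonempty.

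Let $v$ be a vertex of $\mathcal F$. Then $\psi(v)=0$. On a half-edge $b$ of $\mathcal C$ at $v$ we have $\psi_b'\ne0$, so (9) gives $\varphi'_b=0$. On edges outside $\mathcal C\cup\mathcal F$ we have $\varphi\equiv0$. Hence $\varphi|_{\mathcal F}$ satisfies the Kirchhoff conditions of the subgraph $\mathcal F$.

It follows that $(\theta_e)_{e\in\mathcal F}$ lies in a fixed set of positive codimension. Since $\mathcal F\cap\mathcal C=\emptyset$, the Claim gives total codimension at least $3$. ∎

## 5. Growth of the gaps: proof of Theorem 3(b)

The dimension bound alone does not suffice, because eigenvalues might separate very slowly near $Z$. We need a volume estimate.

Let $g(\theta)$ be the least distance between two eigenvalues of $U(\theta)$, listed with multiplicity. This function is continuous and semialgebraic. Put $Y_\eta=\{g\le\eta\}$. We write $|\cdot|$ for Lebesgue measure.

**Proposition 9.** *There is $\delta>0$ such that $|Y_\eta|\le C\eta^{1+\delta}$ for small $\eta>0$.*

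*Proof.* We may assume $Y_0\ne\emptyset$. By (8), $Y_0=Z+\mathbb R\mathbf 1$, so $\dim Y_0\le N-2$ by Theorem 3(a). Let $\pi_e:\mathbb T^N\to\mathbb T^{N-1}$ forget the coordinate $\theta_e$. Then $\pi_eY_0$ has positive codimension. By (S4) and (S5),
$$|\pi_eY_\eta|\le C\eta^{\delta_0}.\tag{15}$$

By (S2) we can choose orthonormal $\iota$-fixed vectors $z,\zeta$ and numbers $\alpha,\beta$, all depending semialgebraically on $\theta$, such that
$$Uz=\alpha z,\qquad U\zeta=\beta\zeta,\qquad|\alpha-\beta|=g .$$
Define the bounded functions
$$\rho_e=|\langle\Pi_ez,z\rangle-\langle\Pi_e\zeta,\zeta\rangle|+|\langle\Pi_ez,\zeta\rangle|,\qquad\rho=\sum_e\rho_e .$$

**Step 1.** We show that every semialgebraic set $A\subset Y_\eta$ satisfies
$$\int_A\rho_e\le C\eta\,|\pi_eA|.\tag{16}$$

Fix all coordinates except $\theta_e$. By (S3), apart from finitely many points, the circle splits into a uniformly bounded number of arcs with two properties. On each arc the chosen functions are $C^1$, and the real and imaginary parts of $\alpha/\beta$ and of each $z_b$ are monotone.

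Differentiate the eigenvalue equations using (8), and pair with $z$ and $\zeta$. This gives
$$\alpha'=i\alpha\langle\Pi_ez,z\rangle,\qquad\beta'=i\beta\langle\Pi_e\zeta,\zeta\rangle,\qquad i\beta\langle\Pi_ez,\zeta\rangle=(\alpha-\beta)\langle z',\zeta\rangle .$$
Hence $\rho_e\le|(\alpha/\beta)'|+g|z'|$.

We have $|z|=1$, and $|\alpha/\beta-1|\le\eta$ on $\{g\le\eta\}$. By monotonicity, on each arc $\int|z'|\le C$ and $\int_{\{g\le\eta\}}|(\alpha/\beta)'|\le4\eta$. So $\int_{\{g\le\eta\}}\rho_e\,d\theta_e\le C\eta$, and Fubini's theorem gives (16).

**Step 2.** We show that, for $r\ge\eta$,
$$|\pi_e\{\theta\in Y_\eta:\rho(\theta)\le r\}|\le Cr^2.\tag{17}$$

We may assume that $r$ is small. Take $\theta\in Y_\eta$ with $\rho(\theta)\le r$. Translate $\theta$ by a multiple of $\mathbf 1$, keeping the same vectors $z,\zeta$, so that $\alpha=1$. Then $|\beta-1|\le r$, and the eigenvalue equations read
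$$z_{\bar b}=e^{-i\theta_{e(b)}}\bar z_b,\qquad\zeta_{\bar b}=\beta e^{-i\theta_{e(b)}}\bar\zeta_b.\tag{18}$$
The bound $\rho\le r$ now gives $|\zeta_b|^2=|z_b|^2+O(r)$ and $\operatorname{Re}(z_b\bar\zeta_b)=O(r)$. So the matrix
$$F_b=\begin{pmatrix}\operatorname{Re}z_b&-\operatorname{Im}z_b\\ \operatorname{Re}\zeta_b&-\operatorname{Im}\zeta_b\end{pmatrix}$$
satisfies $F_bF_b^{\mathsf T}=|z_b|^2I+O(r)$. The symmetric matrix $F_b^{\mathsf T}F_b$ has the same eigenvalues, so it satisfies the same estimate.

Since $z$ and $\zeta$ are $\iota$-fixed, the first column $\Phi_v$ of $F_b$ depends only on $v=v(b)$, and the second columns $\Phi_b'$ sum to zero at each vertex. We have $|\Phi_v|^2=|z_b|^2+O(r)$ and $|z_b|=|z_{\bar b}|$. Connectedness and $|z|=1$ then give $|z_b|^2=\frac1{2N}+O(r)$ for all $b$. Identifying $\mathbb R^2$ with $\mathbb C$, we obtain angles $\tau_v$ and signs $\sigma_b$ such that
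$$\Phi_v=(2N)^{-1/2}e^{i\tau_v}+O(r),\qquad\Phi_b'=i\sigma_b\Phi_v+O(r).$$

For small $r$, this forces $\sum_{b\text{ at }v}\sigma_b=0$. So every degree is even, and hence at least four. Thus $N\ge2V$.

If $b$ leads from $v$ to $w$, the real parts of (18) give
$$\Phi_w=\Phi_v\cos\theta_{e(b)}+\Phi_b'\sin\theta_{e(b)}+O(r).$$
Therefore $\theta_{e(b)}=\sigma_b(\tau_w-\tau_v)+O(r)$ modulo $2\pi$.

The differences $\tau_w-\tau_v$ involve $V-1$ parameters, and undoing the translation adds one more. So $\theta$ lies within $O(r)$ of one of finitely many fixed subtori of dimension at most $V$. Their projections to $\mathbb T^{N-1}$ have codimension at least $N-1-V\ge V-1\ge2$. Now (S5) gives (17).

**Step 3.** By (17), the part of $Y_\eta$ where $\rho\le\eta$ has measure $O(\eta^2)$. The rest is covered by $O(\log(1/\eta))$ sets $A_r=\{\theta\in Y_\eta:r<\rho\le2r\}$ with $r\ge\eta$. By (15), (16) and (17),
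$$r|A_r|\le\sum_e\int_{A_r}\rho_e\le C\eta\min(r^2,\eta^{\delta_0})\le Cr\,\eta^{1+\delta_0/2}.$$
The proposition follows with $\delta=\delta_0/3$. ∎

*Proof of Theorem 3(b).* Let $Z_\eta$ be the set where $U(\theta)$ has at least two eigenvalues within $\eta$ of $1$. By (8), the set $\{t\in[0,2\pi):\theta+t\mathbf 1\in Z_\eta\}$ has measure $O(\eta)$, and it is empty unless $\theta\in Y_{2\eta}$. Integrating in $\theta$ gives
$$|Z_\eta|\le C\eta\,|Y_{2\eta}|.\tag{19}$$

Fix a box $\mathcal B=[m^{-1},m]^N$. Constants may now depend on $m$. Write $k_n=\sqrt{\lambda_n}$. For integers $j\ge1$ and small $\eta>0$, put
$$\mathcal B_j(\eta)=\{\ell\in\mathcal B:\ j\le k_n<j+1\text{ and }k_{n+1}-k_n\le\eta\text{ for some }n\}.$$
For such $\ell$ and $n$, we claim that $k\ell\in Z_{C\eta}$ for all $k\in[k_n,k_n+\eta]$.

Choose unit vectors $z$ and $\zeta$ fixed by $U(k_n\ell)$ and $U(k_{n+1}\ell)$ respectively. If $k_n=k_{n+1}$, take them orthogonal. Otherwise, with $D=\operatorname{diag}(\ell_{e(b)})$,
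$$\langle z,\zeta\rangle=\langle U(k_n\ell)z,U(k_{n+1}\ell)\zeta\rangle=\langle e^{-i(k_{n+1}-k_n)D}z,\zeta\rangle .$$
Expanding the exponential gives $|\langle Dz,\zeta\rangle|\le C\eta$. Since $m^{-1}\le D\le m$, in both cases $|az+a'\zeta|\ge c(|a|+|a'|)$ for all $a,a'\in\mathbb C$. Hence $|(U(k\ell)-I)\xi|\le C\eta|\xi|$ for all $\xi$ in the two-dimensional span of $z$ and $\zeta$. The claim follows from the spectral theorem for $U(k\ell)$.

By scaling and periodicity, $|\{\ell\in\mathcal B:k\ell\in A\}|\le C|A|$ for every measurable $A\subset\mathbb T^N$ and every $k\ge1$. By the claim and Fubini's theorem,
$$\eta\,|\mathcal B_j(\eta)|\le\int_j^{j+2}|\{\ell\in\mathcal B:k\ell\in Z_{C\eta}\}|\,dk\le C|Z_{C\eta}| .$$
Together with (19), this gives
$$|\mathcal B_j(\eta)|\le C|Y_{C\eta}|.\tag{20}$$

Choose $\varepsilon>0$ with $(1-2\varepsilon)(1+\delta)>1$. By (20) and Proposition 9, the measures $|\mathcal B_j(j^{-1+2\varepsilon})|$ are summable. By the Borel–Cantelli lemma, almost every $\ell\in\mathcal B$ lies in only finitely many of these sets. For such $\ell$ and all large $n$, with $j=\lfloor k_n\rfloor$,
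$$\lambda_{n+1}-\lambda_n\ge2k_n(k_{n+1}-k_n)\ge2j^{2\varepsilon}\ge n^\varepsilon,$$
where the last step uses (1). Since $\varepsilon$ does not depend on $m$, letting $m\to\infty$ finishes the proof. ∎

This also completes the proof of Theorem 2.

## 6. The role of the hypotheses

**Some lengths must be excluded.** On the interval $[-1,1]$ the eigenvalues are $(\pi j/2)^2$, $j\geq 0$, so Proposition 6 applies to all large ones. By uniqueness, the corresponding bound state is even for even $j$ and odd for odd $j$.

Now take the star with three edges of length $1$. Placing half of an even state of mass $2\mu/3$ on each edge gives one pair of bound states of mass $\mu$. Placing an odd state of mass $\mu$ on two edges, and zero on the third, gives three pairs. So for any fixed $T_0$, at least $\frac4\pi\sqrt{2T/\mu}-O(1)$ pairs have energy in $(T_0,T]$. Since $L=3$, the Weyl law of Theorem 2 fails for these lengths.

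**Non-admissible graphs.** Theorem 2 fails on the circle, where nonconstant bound states can be translated. Theorem 3(b) fails for all lengths on any graph with two loops. Indeed, loops of lengths $\ell_1,\ell_2$ carry the eigenvalues $(2\pi j/\ell_1)^2$ and $(2\pi j'/\ell_2)^2$. By Dirichlet's approximation theorem, these are within a bounded distance of each other infinitely often.

We do not prove a Weyl law for general non-admissible graphs. However, *on every graph other than the circle, for almost every $\ell$, the conclusion of Proposition 6(ii) holds for a set of indices $n$ of density one.*

To see this, combine generic simplicity [4, 12] with the argument of Lemma 7 to get $\dim Z\le N-2$. Then $Y_0$ has positive codimension, and $|Y_\eta|\le C\eta^{\delta_0}$ by (S4) and (S5). The proof of (20) did not use admissibility, so $\sum_jj^{-1}|\mathcal B_j(j^{-1/2})|<\infty$. For almost every $\ell$, the integers $j$ with $\ell\in\mathcal B_j(j^{-1/2})$ therefore have summable reciprocals, and so have density zero. By (1), $\gamma_n\to\infty$ along a set of density one.

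## References

1. L. Alon, *Generic Laplace eigenfunctions on metric graphs*, arXiv:2203.16111.
2. A. Ambrosetti, A. Malchiodi, *Nonlinear Analysis and Semilinear Elliptic Problems*, Cambridge University Press, 2007.
3. F. Barra, P. Gaspard, *On the level spacing distribution in quantum graphs*, J. Stat. Phys. 101 (2000).
4. G. Berkolaiko, W. Liu, *Simplicity of eigenvalues and non-vanishing of eigenfunctions of a quantum graph*, J. Math. Anal. Appl. 445 (2017); arXiv:1601.06225.
5. J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.
6. T. Chamberlain, *On spectra of metric tree graphs*, arXiv:2412.02200.
7. X. Chang, L. Jeanjean, N. Soave, *Normalized solutions of $L^2$-supercritical NLS equations on compact metric graphs*, arXiv:2204.01043.
8. R. Chiappinelli, *On spectral asymptotics and bifurcation for elliptic operators with odd superlinear term*, Nonlinear Anal. 13 (1989).
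9. Y. Colin de Verdière, *Semi-classical measures on quantum graphs and the Gauß map of the determinant manifold*, Ann. Henri Poincaré 16 (2015); arXiv:1311.5449.
10. S. Dovetta, *Existence of infinitely many stationary solutions of the $L^2$-subcritical and critical NLSE on compact metric graphs*, J. Differential Equations 264 (2018).
11. S. Dovetta, L. Guo, *Uniqueness and non-uniqueness of least energy normalized solutions for nonlinear Schrödinger equations on compact metric graphs*, arXiv:2608.23710.
12. L. Friedlander, *Genericity of simple eigenvalues for a metric graph*, Israel J. Math. 146 (2005), 149–156.
13. D. Galant, T. Weth, *Normalized solutions of Nehari–Pankov type to mass-supercritical indefinite variational problems*, arXiv:2601.10941.
14. L. Jeanjean, L. Song, *Sign-changing prescribed mass solutions for $L^2$-supercritical NLS on compact metric graphs*, arXiv:2501.14642.
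15. M. Struwe, *Variational Methods*, 4th ed., Springer, 2008, Chapter II.
16. L. van den Dries, *Tame Topology and O-minimal Structures*, Cambridge University Press, 1998.
17. R. Wongkew, *Volumes of tubular neighbourhoods of real algebraic varieties*, Pacific J. Math. 159 (1993).
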